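\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsthm}
\usepackage[colorlinks=true, linkcolor=black, citecolor=blue, urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title[Non-decaying solutions of KdV-type equations]{Global non-decaying solutions of KdV-type equations without integrability}
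\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that Korteweg--de Vries-type equations with quadratic nonlinearity and dispersion $\p_x|D|^\alpha$, $\alpha>1$, are globally well-posed for all initial data which are bounded together with their derivatives. Lower order dispersive terms of either sign are allowed. This covers the dispersion-generalized Benjamin--Ono equations, the Benjamin equation, and the Kawahara equation. The solutions grow at most polynomially in time, and spatial almost periodicity persists, without smallness or Diophantine conditions. The known results of this kind, for the Korteweg--de Vries and Benjamin--Ono equations, depend on complete integrability. Our proof is a downward induction on the frequency, in which interaction Morawetz estimates take the place of the higher conservation laws.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
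\tableofcontents

\section{Introduction}

The global solvability of nonlinear dispersive equations with bounded, non-decaying initial data is a long-standing problem. It has received the most attention for the Korteweg--de Vries equation
\begin{equation}
\label{eq:kdv}
\tag{KdV}
\p_t u - \p_x^3 u + \p_x (u^2) = 0,
\end{equation}
where it underlies Deift's questions~\cite{Deift} on almost periodic data. Global well-posedness for arbitrary smooth bounded data was recently established by Wang, both for~\eqref{eq:kdv}~\cite{WangKdV} and for the Benjamin--Ono equation~\cite{WangBO}. The first proof uses commuting flows, and the second uses the Lax pair.

In this paper, we solve the problem for the family
\begin{equation}
\label{eq:main}
\tag{fKdV}
\p_t u + \p_x \big( \theta(D) u + u^2 \big) = 0, \qquad \theta(\xi) = |\xi|^\alpha + \sum_{l=1}^J \lambda_l |\xi|^{\alpha_l},
\end{equation}
where $u \colon \R \times \R \to \R$, $D = -\ii\p_x$, and
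\begin{equation*}
\alpha > 1, \qquad 0 < \alpha_l < \alpha, \qquad \lambda = (\lambda_1,\dots,\lambda_J) \in \R^J.
\end{equation*}
The size and sign of the leading coefficient of $\theta$ can be changed by rescaling $u$ and $t$. Besides~\eqref{eq:kdv}, the family contains the \emph{dispersion-generalized Benjamin--Ono equations} ($\theta = |\xi|^\alpha$, $1<\alpha<2$), the \emph{Benjamin equation}~\cite{Benjamin} for interfacial waves with surface tension ($\theta = \xi^2 + \lambda_1|\xi|$), and the \emph{Kawahara equation}~\cite{Kawahara} ($\theta = \xi^4 + \lambda_1\xi^2$). None of these is known to be integrable.

The obstacle is the unbounded group velocity. The mass $\int u^2\,dx$ is infinite, so only its local conservation law is available, and the mass flux contains derivatives of $u$. The local energy controls this flux, but the energy flux contains still more derivatives, and there is no further conservation law to turn to. One has to exclude a cascade in which mass from a large region concentrates and produces faster waves, which then collect mass from a larger region, and so on.

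\subsection{Main results}

Let $C^\infty_b(\R)$ be the space of real-valued functions which are bounded together with all their derivatives. The operator $\theta(D)$ acts on this space, since $\theta(\xi)(1+\xi^2)^{-m}$ is the Fourier transform of an integrable function when $m$ is large. A \emph{bounded smooth solution} is a solution which is bounded, together with all its spacetime derivatives, on compact time intervals.

\begin{theorem}[Bounded solutions]
\label{thm:main}
Let $\alpha > 1$ and $u_0 \in C^\infty_b(\R)$.

(Existence) There is a bounded smooth solution $u$ of~\eqref{eq:main} on $\R \times \R$ with $u(0) = u_0$.

(Uniqueness) On any time interval containing $0$, it is the only bounded smooth solution with this initial datum.

(\emph{A priori} estimates) For every integer $k \geq 0$ and every $\delta > 0$,
\begin{equation}
\label{eq:growth}
\norm{\p_x^k u(t)}_{L^\infty(\R)} \leq C (1+|t|)^{\frac{k+\alpha}{\alpha-1} + \delta}.
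\end{equation}
Here $C$ depends only on $\theta$, $k$, $\delta$, and an upper bound for $\norm{u_0}_{W^{n,\infty}}$, where $n = 2\max(k+1, \lceil 4\alpha \rceil + 1)$.

(Local stability) If $u_0^{(m)}$ is bounded in $C^\infty_b(\R)$ and converges to $u_0$ locally uniformly, then the corresponding solutions converge to $u$ in $C^\infty_{\rm loc}(\R\times\R)$.
\end{theorem}

In particular, data such as $A\cos x + A\cos\sqrt{2}x$ generate global solutions for every amplitude $A$. Their spatial structure is preserved:

\begin{corollary}[Almost periodic solutions]
\label{cor:ap}
If $u_0 \in C^\infty_b(\R)$ is Bohr almost periodic, then so is $u(t)$ for every $t \in \R$, with the same frequency module. If $u_0(x) = U_0(xe)$ with $U_0 \in C^\infty(\T^d)$ and $e \in \R^d$, then $u(t,x) = U(t,xe)$ for a continuous function $U$ on $\R \times \T^d$.
\end{corollary}

\begin{proof}
Suppose that $u_0(\cdot + x_m)$ is uniformly Cauchy. We claim that $u(t,\cdot+x_m)$ is too. Otherwise, there are $m_i,m_i' \to \infty$ and $y_i \in \R$ such that $|u(t,y_i + x_{m_i}) - u(t,y_i+x_{m_i'})|$ stays away from zero. Along a subsequence, $u_0(\cdot + y_i + x_{m_i})$ and $u_0(\cdot+y_i+x_{m_i'})$ converge locally uniformly to the same limit, which contradicts local stability. Bochner's criterion and the module containment theorem~\cite{Fink} now show that $u(t)$ is almost periodic and that its module is contained in that of $u_0$. Exchanging the times $0$ and $t$ gives equality. For the last assertion, let $U(t,\phi)$ be the value at $(t,0)$ of the solution with initial datum $x \mapsto U_0(\phi + xe)$.
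\end{proof}

\subsection{Comparison with existing literature}

\subsubsection*{Integrable equations} Damanik and Goldstein~\cite{DG} constructed global solutions of~\eqref{eq:kdv} from small analytic quasi-periodic data with Diophantine frequencies, and these solutions are almost periodic in time~\cite{BDGL}. Kotani~\cite{Kotani} constructed the KdV flow on large classes of non-decaying data by spectral methods; see~\cite{KWXZ} for the cubic Schr\"odinger equation. Chapouto, Killip, and Vi\c{s}an~\cite{CKV} proved that bounded solutions of~\eqref{eq:kdv} are unique and that rough almost periodic data can lose their almost periodicity. The results closest to ours are those of Wang~\cite{WangKdV,WangBO} mentioned above. For $\alpha = 2$, the exponent in~\eqref{eq:growth} is the exponent $k+2+\delta$ of~\cite{WangKdV}. Hence, that bound does not depend on integrability either.

\subsubsection*{Non-integrable equations} For decaying data, the dispersion-generalized Benjamin--Ono equations are globally well-posed in $L^2$~\cite{HIKK}. Without decay, Papenburg~\cite{Papenburg} and Schippa~\cite{Schippa} developed local theories for quasi-periodic data. Zhao~\cite{Zhao} proved local well-posedness for a broad class of dispersive equations with general bounded data. His norms measure each dyadic frequency on intervals whose length is the corresponding group velocity, and we use the same length scale. Dodson, Soffer, and Spencer~\cite{DSS} studied bounded data for lattice and regularized Schr\"odinger equations. We are not aware of an earlier global result for general smooth bounded data, or for general large quasi-periodic data, for any member of~\eqref{eq:main} other than~\eqref{eq:kdv}.

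\subsubsection*{Techniques} Interaction Morawetz estimates are due to Colliander, Keel, Staffilani, Takaoka, and Tao~\cite{CKSTT2}, and their bilinear form to Planchon and Vega~\cite{PV}. Multilinear corrections to conserved quantities were developed for~\eqref{eq:kdv} in~\cite{CKSTT1}. Our main debt is to Ifrim and Tataru~\cite{IT1,IT4}. For cubic equations with small $L^2$-based data, they perform the corrections at the level of density-flux identities, and they obtain $L^6$ and bilinear $L^2$ bounds from a defocusing sign on the diagonal. Sections~\ref{sec:laws} and~\ref{sec:morawetz} adapt their method to a quadratic nonlinearity, in uniformly local spaces, and with no dispersive information at low frequencies. The resulting recursion is related to Dodson's long-time Strichartz estimates~\cite{Dodson} and to the long-time bilinear estimates of Su and Zhao~\cite{SuZhao}. The idea of comparing the largest possible speed in a region with the size of that region comes from the theory of infinite particle systems~\cite{FritzDobrushin}.

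\subsection{Strategy of the proof}

We work on a time interval of length $T$ and argue downward in frequency.

\subsubsection*{Induction on scales} Suppose that the part of $u$ above frequency $M$ is known to be tiny. Then mass travels at speed at most about $M^\alpha$, so an interval of length $R = TM^\alpha$ contains mass $O(R)$. Under the scaling
\begin{equation}
\label{eq:scaling}
u \to M^{-\alpha} u(M^{-\alpha-1}t, M^{-1}x), \qquad \lambda_l \to M^{\alpha_l - \alpha}\lambda_l,
\end{equation}
which sends frequency $M$ to frequency $1$, this mass becomes $O(TM^{1-\alpha})$. Since $\alpha > 1$, we arrive at a small data problem, though on a very long time interval. We prove that the solution at frequency $\sim 1$ is then essentially bounded by the \emph{square} of its high frequency tail (Proposition~\ref{pro:key}). This allows us to pass from $M$ to $M/2$, until $M \approx T^{1/(\alpha-1)}$.

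\subsubsection*{Small data estimates} After normal form corrections, the mass in a frequency band changes only through interactions which are controlled by bilinear $L^2$ norms and $L^6$ norms. These are in turn controlled by interaction Morawetz estimates. The $L^6$ estimate requires that a wave packet be defocused by the combined effect of its mean flow and its second harmonic. This is the inequality
\begin{equation}
\label{eq:sign}
\frac{1}{\alpha+1} - \frac{1}{2^{\alpha+1}-2} > 0,
\end{equation}
which again holds for $\alpha > 1$. The same threshold governs the modulational stability of small periodic waves~\cite{Johnson}.

\subsubsection*{Iteration} These estimates do not close, because each of them involves a wider range of frequencies on its right-hand side. Indeed, the solution may contain solitary waves, which do not disperse. However, each round gains a positive power of the small mass, while the length of the time interval is only a fixed negative power of it. Finitely many rounds therefore suffice. All symbols can then be taken compactly supported, and the necessary divisions can be done locally.

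\subsection{On the restriction $\alpha>1$}

At $\alpha = 1$, both the smallness of $TM^{1-\alpha}$ and~\eqref{eq:sign} fail. Thus, our argument says nothing about non-integrable perturbations of the Benjamin--Ono equation. It also uses that the nonlinearity is quadratic, since for higher powers the rescaled mass is not small. We do not claim that the exponent in~\eqref{eq:growth} or the number of derivatives $n$ is optimal.

\section{Multilinear theory}
\label{sec:multilinear}

We write $\omega(\xi) = \xi\theta(\xi)$, $\la y\ra = 1+|y|$, and $f^y = f(\cdot + y)$ for spatial translations. For $\xi \in \R^n$, let
\begin{equation*}
\kappa = \xi_1 + \dots + \xi_n, \qquad \Omega = \omega(\xi_1) + \dots + \omega(\xi_n).
\end{equation*}
All cut-off functions are real-valued. We fix an even $\chi_0 \in C^\infty_0(-2,2)$ with $\chi_0 = 1$ on $[-1,1]$ and set $P_{\leq M} = \chi_0(D/M)$ and $P_{>M} = 1 - P_{\leq M}$.

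Sections~\ref{sec:multilinear}--\ref{sec:morawetz} concern the rescaled equation, in which $|\lambda|$ is small. Every cut-off will be chosen for $\lambda = 0$, and every non-vanishing or positivity condition will be checked for $\lambda = 0$ on a compact set. Since $\theta$ is affine in $\lambda$, these conditions persist, with uniform constants, when $|\lambda|$ is small. The support of a function depending on $\lambda$ means a fixed compact set containing its supports for all such $\lambda$.

\subsection{Symbols}

Let $\sigma = \frac12\min(1,\alpha_1,\dots,\alpha_J)$. Let $\cF$ be the Banach algebra of functions
\begin{equation*}
m(\xi) = \int_{\R^n} e^{\ii w\cdot\xi}\,d\mu(w), \qquad \norm{m}_{\cF} = \int_{\R^n} \la w\ra^\sigma \,d|\mu|(w) < \infty.
\end{equation*}
For $m \in \cF$ and bounded continuous functions $f_1,\dots,f_n$, we define
\begin{equation*}
m[f_1,\dots,f_n] = \int_{\R^n} f_1^{w_1}\cdots f_n^{w_n}\,d\mu(w), \qquad m[f] = m[f,\dots,f].
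\end{equation*}
A \emph{symbol} is a function which agrees near each point of its domain with an element of $\cF$. Smooth functions are symbols. Products of symbols, and compositions of symbols with linear maps, are symbols. Compactly supported symbols belong to $\cF$, and they satisfy $\p_x m[f] = \ii(\kappa m)[f]$.

The function $|\xi|^\beta$ is a symbol when $\beta > \sigma$, because its dyadic piece at scale $2^{-k} \leq 1$ has norm $O(2^{-k(\beta-\sigma)})$. Hence, $\theta$, $\omega'$, and
\begin{equation}
\label{eq:cdef}
c(\xi_1,\xi_2) = \int_0^1 \omega'(s\xi_1 - (1-s)\xi_2)\,ds = \frac{\omega(\xi_1)+\omega(\xi_2)}{\xi_1+\xi_2}
\end{equation}
are symbols. The function $c$ is symmetric, even, and smooth where $\xi_1\xi_2<0$, and $c(r,-r) = \omega'(r)$.

\begin{lemma}[Freezing a symbol]
\label{lem:freeze}
Let $m$ be a symbol near $\xi^0$. For small $h>0$, there is a measure $\mu_h$ such that
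\begin{equation*}
m(\xi) = m(\xi^0) + \int e^{\ii w\cdot\xi}\,d\mu_h(w) \ \text{ on } \xi^0 + [-h,h]^n, \qquad \int \la hw\ra^\sigma\,d|\mu_h| \les h^\sigma.
\end{equation*}
The constant is locally uniform in $\xi^0$. If $m(\xi^0) \neq 0$, then $1/m$ is a symbol near $\xi^0$.
\end{lemma}

\begin{proof}
We may assume that $\xi^0 = 0$ and that $m\in\cF$, with measure $\mu$. Let $\int e^{\ii w\cdot\xi}b(w)\,dw$ be a test function equal to $1$ on $[-1,1]^n$, and let $\mu_h$ have the density $\int h^n[b(hw-hy) - b(hw)]\,d\mu(y)$. The estimate follows from
\begin{equation*}
\int \la w\ra^\sigma|b(w-hy)-b(w)|\,dw \les |hy|^\sigma.
\end{equation*}
The last assertion follows from a Neumann series, since $\la hw\ra^\sigma$ is submultiplicative.
\end{proof}

\subsection{Uniformly local estimates}

Let $\Lambda \geq 1$, and let $I = [0,\Lambda']$ with $\Lambda'\leq\Lambda$. We define $\norm{f}_{U^p} = \sup_{x_0}\norm{f}_{L^p(x_0,x_0+\Lambda)}$ and, for functions on $I \times \R$,
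\begin{equation*}
\norm{f}_{\infty,p} = \sup_{t\in I}\norm{f(t)}_{U^p}, \qquad \norm{f}_p = \sup_{x_0\in\R}\norm{f}_{L^p(I\times(x_0,x_0+\Lambda))}.
\end{equation*}
These norms are translation invariant and obey H\"older's inequality. Until the end of Section~\ref{sec:morawetz}, $u$ is a bounded smooth solution of~\eqref{eq:main} on $I\times\R$ satisfying
\begin{equation}
\label{eq:standing}
\norm{u}_{\infty,2}\leq\eps\leq1, \qquad \nu := \Lambda^2\norm{P_{>1}u}_{L^\infty(I\times\R)}^2 \leq \eps^2.
\end{equation}
In particular, $\norm{\psi(D)u}_{L^\infty}\les\eps$ for each $\psi\in C^\infty_0(\R)$. Implicit constants never depend on $u$, $\eps$, $\Lambda$, or $\Lambda'$.

A \emph{wave} is a function $z = \psi(D)u$ with $\psi\in C^\infty_0(0,\infty)$. Since $u$ is real, $\bar z = \psi(-D)u$. We use the following notation:
\begin{itemize}
\item $\sA$ is a finite sum of terms $\norm{z}_{\infty,2}^2$, and $\sA_0$ is a finite sum of terms $\norm{z(0)}_{U^2}^2$, where $z$ is a wave.
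\item $\sS$ is a finite sum of terms $\norm{z}_6^6$, where $z$ is a wave.
\item $\sB$ is a finite sum of terms of the two types
\begin{equation}
\label{eq:Btypes}
\sup_{y\in\R}\norm{\p_x(z\,\overline{\tilde z^{y}})}_2^2, \qquad \sup_{y\in\R}\norm{z\,\ell^y}_2^2.
\end{equation}
Here $z = \psi(D)u$ and $\tilde z$ are waves, and $\ell = \psi_0(D)u$, where $\psi_0 \in C^\infty_0(-r,r)$ and $r = \min\supp\psi$.
\item $\sW$ is a sum $\sB+\sS$.
\end{itemize}
Like an implicit constant, each of these sums may change from one occurrence to the next. For example, $\sS\les\eps\sW$ means that for each choice of the left-hand side, there is a choice of the right-hand side for which the estimate holds. The cut-offs involved do not depend on $u$, $\eps$, $\Lambda$, or $\Lambda'$. We never absorb these sums into the left-hand side.

Let $f_i = \psi_i(D)u$, where $\psi_i$ is supported sufficiently close to a point $\xi_i^0$. Uniformly in $y_1,y_2$, we have
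\begin{align}
\label{eq:pair1}
\norm{f_1^{y_1}f_2^{y_2}}_2^2 &\les \sB \quad\text{if } |\xi_1^0|\neq|\xi_2^0|,\\
\label{eq:pair2}
\norm{\p_x(f_1^{y_1}f_2^{y_2})}_2^2 &\les \sB \quad\text{if } \xi_1^0\xi_2^0<0.
\end{align}
Only~\eqref{eq:pair1} with $\xi^0_1,\xi^0_2\neq0$ requires comment. After conjugating one factor, we may assume that $\xi_1^0\xi_2^0<0$. The spectrum of the product is then compact and avoids the origin, so the product is the convolution of its derivative with a Schwartz function. In this case, only the first type in~\eqref{eq:Btypes} is needed. In view of~\eqref{eq:pair2}, we call $\xi_i+\xi_l$ a \emph{null factor} in a region where $\xi_i\xi_l<0$.

A point $\xi\in\R^n$ is \emph{monochromatic} if all $|\xi_i|$ are equal. It is \emph{transversal} if one can select two disjoint pairs of coordinates such that the two moduli within each pair are different. If $n\geq4$ and $\xi$ is not transversal, then at least $n-1$ of its coordinates have the same modulus. Indeed, order the moduli and consider the pairs $(1,n-1)$ and $(2,n)$. Finally, a compactly supported symbol is \emph{admissible} if each point of its support has at least two non-zero coordinates.

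\begin{lemma}[Multilinear estimates]
\label{lem:multi}
Let $m$ be a compactly supported symbol on $\R^n$, $n\geq2$.
\begin{enumerate}
\item[(i)] $\norm{m[u]}_{\infty,1}\les\eps^n$. If $m$ is admissible, then also $\norm{m[u]}_{\infty,1}\les\eps^{n-2}\sA$.
\item[(ii)] If $\supp m$ consists of transversal points, then $\norm{m[u]}_1\les\eps^{n-4}\sB$.
\item[(iii)] If $n\geq5$, $m$ is admissible, and $\supp m$ has no monochromatic point, then $\norm{m[u]}_1\les\eps^{n-5}(\eps\sB+\sB^{1/2}\sS^{1/2})$.
\item[(iv)] If $n\geq6$ and $m$ is admissible, then $\norm{m[u]}_1\les\eps^{n-6}(\sS+\eps\sW)$.
\end{enumerate}
The same bounds hold uniformly when the arguments are translates of $u$.
\end{lemma}

\begin{proof}
By a partition of unity, we may assume that $m$ is supported close to a point $\xi^0$ of the original support. Then $m[u]$ is an integral of products of translates of functions $f_i$ as above, and we apply H\"older's inequality. Factors not mentioned below are placed in $L^\infty$. For (i), place two factors in $U^2$. If $\xi^0$ is transversal, use~\eqref{eq:pair1} twice. If it is neither transversal nor monochromatic, then $n-1$ coordinates have a common modulus, which is positive by admissibility. Pair the remaining coordinate with one of them, and place three others in $L^6$. If $\xi^0$ is monochromatic, place six factors in $L^6$.
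\end{proof}

\begin{lemma}[Vanishing on the diagonal]
\label{lem:diag}
Let $m\in\cF$ be supported in a fixed compact subset of $\{\xi_1,\xi_3,\xi_5>0>\xi_2,\xi_4,\xi_6\}$, and suppose that $m(r,-r,r,-r,r,-r)=0$ for all $r$. Then $\norm{m[u]}_1\les\eps^\sigma\norm{m}_{\cF}\sW$.
\end{lemma}

\begin{proof}
For a suitable wave $Z$, we have $m[u] = \int \Pi(w)\,d\mu(w)$, where
\begin{equation*}
\Pi(w) = Z^{w_1}\bar Z^{w_2}Z^{w_3}\bar Z^{w_4}Z^{w_5}\bar Z^{w_6}.
\end{equation*}
The hypothesis says that the push-forward of $\mu$ under $s(w) = w_1-w_2+w_3-w_4+w_5-w_6$ is zero. We may therefore replace $\Pi(w)$ by $\Pi(w)-\Pi(s(w),0,\dots,0)$. One can move from $w$ to $(s(w),0,\dots,0)$ in five steps, each of which translates one factor $Z$ and one factor $\bar Z$ together by $O(|w|)$. By the fundamental theorem of calculus and~\eqref{eq:pair2}, each step changes $\Pi$ by $O(|w|\eps\sB^{1/2}\sS^{1/2})$ in the norm $\norm{\cdot}_1$. Also, $\norm{\Pi}_1\les\sS$. Hence, the difference is bounded by $\min(1,\eps|w|)\sW\leq\eps^\sigma|w|^\sigma\sW$.
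\end{proof}

From now on, $\varphi(x) = \varphi_0((x-x_0)/\Lambda)$, where $x_0 \in \R$ is arbitrary and $\varphi_0 \geq 0$ is a fixed test function equal to $1$ on $[0,1]$. Since $|\varphi'|\les1/\Lambda$ and $|I|\leq\Lambda$, Lemma~\ref{lem:multi}(i) gives
\begin{equation}
\label{eq:totalderiv}
\Big|\iint\varphi^2\,(\kappa m)[u]\,dx\,dt\Big|\les\eps^2\sA \qquad\text{for admissible $m$ and } n\geq4,
\end{equation}
also with translated arguments.

\begin{lemma}[Interaction identity]
\label{lem:divcurl}
Suppose that $\p_t\rho+\p_xj=s$ and $\p_t\tilde\rho+\p_x\tilde\jmath=\tilde s$ on $I\times\R$, where all functions are smooth. Write $\mathcal N(\rho) = \norm{\rho}_{\infty,1}+\norm{j}_{\infty,1}+\norm{s}_1$. Then
\begin{equation*}
\Big|\iint\varphi^2(\rho\tilde\jmath-j\tilde\rho)\,dx\,dt\Big|\les\norm{\rho}_{\infty,1}\,\mathcal N(\tilde\rho)+\norm{\tilde\rho}_{\infty,1}\,\mathcal N(\rho).
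\end{equation*}
\end{lemma}

\begin{proof}
We have $\p_t(\varphi\rho)+\p_x(\varphi j)=\varphi s+\varphi'j$, and the right-hand side is $O(\mathcal N(\rho))$ in $L^1(I\times\R)$. The same holds for $\tilde\rho$. Differentiate $\iint_{x<x'}(\varphi\rho)(x)(\varphi\tilde\rho)(x')\,dx\,dx'$ in time, and integrate the result over $I$.
\end{proof}

\section{Modified conservation laws}
\label{sec:laws}

Let $m$ be a symmetric symbol supported in $[-K,K]^n$. Choose an even $\chi\in C^\infty_0(\R)$ equal to $1$ on $[-K-3,K+3]$, and define a symbol on $\R^{n+1}$ by
\begin{equation*}
Em(\xi) = \frac{2}{n+1}\sum_{i<l}(\xi_i+\xi_l)\,\chi(\xi_i)\chi(\xi_l)\,m(\xi_i+\xi_l,\dots),
\end{equation*}
where the dots stand for the other $n-1$ coordinates. The equation gives
\begin{equation}
\label{eq:timederiv}
\p_tm[u] = -\ii(\Omega m)[u]-\ii(Em)[u]+e,
\end{equation}
where $e = -n\,m[\p_x(u^2-(\chi(D)u)^2),u,\dots,u]$. This error is quadratic in the tail $g = P_{>1}u$. Indeed,
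\begin{equation*}
u^2-(\chi(D)u)^2 = g^2-(\chi(D)g)^2+2P_{\leq1}u\cdot(1-\chi(D))g,
\end{equation*}
and the last term does not contribute, since its spectrum lies in $\{|\xi|\geq K+1\}$. We estimate all factors in $L^\infty$, using that a wave is pointwise $O(\sA^{1/2})$, and obtain
\begin{equation}
\label{eq:tailerror}
\norm{e}_1\les\nu, \qquad\text{and}\qquad \norm{e}_1\les\nu\sA^{1/2}\ \text{ if $m$ is admissible}.
\end{equation}

We consider two kinds of quadratic densities $m_2[u]$.

\emph{Band densities.} Let $z=\psi(D)u$ with $\psi\in C^\infty_0(r_0,2r_0)$ for some $r_0>0$. The mass $|z|^2$ and the momentum $\operatorname{Im}(\bar z\p_xz)$ have the symbols
\begin{equation*}
\rho_2 = \tfrac12\big(\psi(\xi_1)\psi(-\xi_2)+\psi(\xi_2)\psi(-\xi_1)\big), \qquad p_2=\tfrac12|\xi_1-\xi_2|\,\rho_2.
\end{equation*}

\emph{Low densities.} Let $\psi\in C^\infty_0(-h,h)$ be even and equal to $1$ near the origin. The density $(\psi(D)u)^2$ has the symbol $\psi(\xi_1)\psi(\xi_2)$.

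In each case, $m_2$ is smooth, symmetric, even, and constant near the origin. We set $j_2=c\,m_2$, so that $\Omega m_2=\kappa j_2$, and look for compactly supported symmetric symbols with
\begin{equation}
\label{eq:homological}
Em_2+\Omega m_3=\kappa j_3, \qquad Em_3+\Omega m_4=\kappa j_4+s_4.
\end{equation}
These equations are linear, so local solutions may be glued with a partition of unity.

\subsection{Cubic corrections}

Let $L_1$ and $L_2$ be the sets of permutations of $(0,r,-r)$ and of $(-2r,r,r)$, respectively, where $r\neq0$. They correspond to the mean flow and the second harmonic.

\begin{lemma}[Cubic division]
\label{lem:cubic}
The first equation in~\eqref{eq:homological} has an even solution $(m_3,j_3)$ with the following properties.
\begin{enumerate}
\item[(a)] The symbol $m_3$ vanishes near the origin and is smooth near $L_2$. Near each point $(0,r,-r)$ of its support,
\begin{equation}
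\label{eq:m3form}
m_3 = \frac{N(\xi)}{c(\xi_2,\xi_3)-\theta(\xi_1)},
\end{equation}
where $N$ is smooth and the denominator does not vanish.
\item[(b)] For a band density and $|r|\in\supp\psi$, we have
\begin{align}
\label{eq:nearL1}
j_3 &= c(\xi_2,\xi_3)\,m_3+\tfrac23m_2(\xi_2,\xi_3) &&\text{near }(0,r,-r),\\
\label{eq:nearL2}
j_3 &= Vm_3, \quad m_3=\frac{Em_2}{\kappa V-\Omega} &&\text{near }(-2r,r,r),
\end{align}
where $V=\frac12(\omega'(\xi_2)+\omega'(\xi_3))$.
\item[(c)] For a band density, $m_3$ and $j_3$ are admissible, and their supports have no monochromatic point. For a low density, the monochromatic points of their supports lie in $[-h,h]^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We solve the equation on five open sets, each invariant under permutations and under $\xi\to-\xi$.

On a small ball $O_0$ about the origin, $Em_2$ is a constant multiple of $\kappa$. We take $m_3=0$ and $j_3$ constant. For a band density, this constant is zero, and we choose the radius smaller than $r_0$.

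Let $O_1$ consist of the permutations of points with $\xi_2\xi_3<0$ and $|\xi_1|<\frac1{10}\min(|\xi_2|,|\xi_3|)$. At such points, $c(\xi_2,\xi_3)>\theta(\xi_1)$. We have $Em_2(0,\xi_2,\xi_3)=(\xi_2+\xi_3)G(\xi_2,\xi_3)$, where
\begin{equation*}
G=\tfrac23\big[m_2(\xi_2,\xi_3)+\chi(\xi_2)\chi(\xi_3)\,m_2(\xi_2+\xi_3,0)\big].
\end{equation*}
Hence, $N=(Em_2-\kappa G)/\xi_1$ is smooth. Since $\kappa\,c(\xi_2,\xi_3)-\Omega=\xi_1(c(\xi_2,\xi_3)-\theta(\xi_1))$, a solution is given by~\eqref{eq:m3form} and $j_3=c(\xi_2,\xi_3)m_3+G$. For a band density, $G=\frac23m_2$.

At $(-2r,r,r)$, we have $\kappa V-\Omega=\omega(2r)-2\omega(r)\neq0$. We use~\eqref{eq:nearL2} on a thin neighborhood $O_2$ of $L_2$ in which no coordinate vanishes.

On $O_3=\{\kappa\neq0\}$, we take $m_3=0$ and $j_3=Em_2/\kappa$.

On $O_4=\{\Omega\,\xi_1\xi_2\xi_3\neq0\}\setminus L_2$, we take $m_3=-Em_2/\Omega$ and $j_3=0$.

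These sets cover $\R^3$: if $\kappa=0$ and $\xi_1\xi_2\xi_3\neq0$, then $\Omega\neq0$ by the strict superadditivity of $r^{\alpha+1}$. All five local solutions vanish outside a fixed ball. We glue them with a symmetric and even partition of unity. Only $O_0$ and $O_1$ meet $L_1$, and only $O_0$ and $O_2$ meet $L_2$. This gives (a) and (b).

Points of $O_1$ have two non-zero coordinates and are not monochromatic. The other contributions are supported in $\supp Em_2$. At a point of this set, after a permutation, both $|\xi_1|$ and $|\xi_2+\xi_3|$ belong to $\supp\psi$. At a monochromatic point, $|\xi_2+\xi_3|$ equals $0$ or $2|\xi_1|$. This gives (c).
\end{proof}

\subsection{Quartic corrections}

\begin{lemma}[Quartic division]
\label{lem:quartic}
The second equation in~\eqref{eq:homological} has a solution such that
\begin{equation}
\label{eq:sources}
\norm{s_4[u]}_1+\norm{(Em_4)[u]}_1\les\sW,
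\end{equation}
and $s_4(\xi)=O(|\xi-\xi^0|^2)$ at each point $\xi^0=(r,-r,r,-r)$, $r>0$. For a band density, $m_4$ and $j_4$ are admissible.
\end{lemma}

\begin{proof}
We solve the equation near each point $\xi^0\in\supp Em_3$. By Lemma~\ref{lem:cubic}(a), $\xi^0\neq0$.

\emph{1. Off the diagonal}. If $\kappa(\xi^0)\neq0$, take $j_4=Em_3/\kappa$. If $\xi^0$ is transversal, take $s_4=Em_3$. Otherwise, $\xi^0$ is a permutation of $(r,r,r,-3r)$ or of $(r,-r,r,-r)$ with $r \neq 0$. In the first case, $\Omega\neq0$, and we take $m_4=-Em_3/\Omega$. The symbols not mentioned are set to zero.

\emph{2. On the diagonal}. Let $\xi^0=(r,-r,r,-r)$ with $r>0$. The cut-offs $\chi$ in $Em_3$ equal $1$ near this point. Write
\begin{equation*}
a=\xi_1+\xi_2,\quad a'=\xi_3+\xi_4,\quad b=\xi_1+\xi_4,\quad b'=\xi_2+\xi_3.
\end{equation*}
Then $a+a'=b+b'=\kappa$, and the diagonal is $\{a=b=\kappa=0\}$. Let $\mathcal I$ be the ideal of symbols near $\xi^0$ generated by $\kappa$, $a^2$, $ab$, and $b^2$. We claim that $Em_3\in\mathcal I$. The six terms of $2Em_3$ form three groups. The first is
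\begin{equation*}
(\xi_1+\xi_3)\,m_3(\xi_1+\xi_3,\xi_2,\xi_4)+(\xi_2+\xi_4)\,m_3(\xi_2+\xi_4,\xi_1,\xi_3).
\end{equation*}
This function is smooth, and it vanishes on the diagonal because $m_3$ is even. It is also invariant under $\xi_1\leftrightarrow\xi_3$ and under $\xi_2\leftrightarrow\xi_4$. Hence, its four partial derivatives are equal on the diagonal. Its restriction to $\{\kappa=0\}$ thus vanishes to second order there, and it belongs to $\mathcal I$ by Taylor's formula.

The second group is $a\,m_3(a,\xi_3,\xi_4)+a'm_3(a',\xi_1,\xi_2)$. Unless it vanishes near $\xi^0$, we may insert~\eqref{eq:m3form}. The product of $a$ or $a'$ with a smooth function vanishing on the diagonal belongs to $\mathcal I$. Modulo $\mathcal I$, we may therefore replace both numerators by $N(0,\xi_1,\xi_2)$ and replace $c(\xi_3,\xi_4)$ by $c_{12}=c(\xi_1,\xi_2)$. What remains is a multiple of
\begin{equation*}
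\frac{a}{c_{12}-\theta(a)}+\frac{a'}{c_{12}-\theta(a')}=\kappa\,\frac{c_{12}-\theta(a)-\theta(a')+c(a,a')}{(c_{12}-\theta(a))(c_{12}-\theta(a'))}\in\mathcal I.
\end{equation*}
The third group is obtained by exchanging $\xi_2$ and $\xi_4$. This proves the claim.

On $\{\kappa=0\}$, the smooth function $\Omega$ is the second difference
\begin{equation*}
\omega(\xi_1)-\omega(\xi_1-a)-\omega(\xi_1-b)+\omega(\xi_1-a-b)=abH,
\end{equation*}
where $H$ is smooth and $H(\xi^0)=\omega''(r)\neq0$. Moreover, $a^2=a\kappa-aa'$ and $b^2=b\kappa-bb'$. Thus, $\mathcal I$ is generated by $\kappa$, $\Omega$, $aa'$, and $bb'$. This gives a local solution in which $s_4$ is a combination of $aa'$ and $bb'$.

\emph{3. Conclusion}. Glue the local solutions and symmetrize. Each piece of $s_4$ either is supported in transversal points or contains two null factors with disjoint indices. Hence, $s_4$ vanishes to second order on the diagonal, and $\norm{s_4[u]}_1\les\sB$ by Lemma~\ref{lem:multi}(ii) and~\eqref{eq:pair2}.

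If the neighborhoods are small, then $|\kappa|<\min_i|\xi_i|$ on $\supp m_4$. Consequently, $Em_4$ is admissible. Its support has no monochromatic point, since $|\kappa|\geq r$ for five coordinates of modulus $r$. Lemma~\ref{lem:multi}(iii) now completes the proof of~\eqref{eq:sources}. For a band density, $Em_3$ is admissible, and hence so are $m_4$ and $j_4$.
\end{proof}

The corrected density $m=\sum_{n=2}^4m_n[u]$ and flux $j=\sum_{n=2}^4j_n[u]$ satisfy $\p_tm+\p_xj=s$. By~\eqref{eq:timederiv}, \eqref{eq:tailerror}, \eqref{eq:homological}, \eqref{eq:sources}, and Lemma~\ref{lem:multi}(i),
\begin{align}
\label{eq:bandlaw}
\norm{m}_{\infty,1}+\norm{j}_{\infty,1}&\les\min(\eps^2,\sA), & \norm{s}_1&\les\sW+\nu\sA^{1/2} &&\text{(band)},\\
\label{eq:lowlaw}
\norm{m}_{\infty,1}+\norm{j}_{\infty,1}&\les\eps^2, & \norm{s}_1&\les\sW+\eps^2 &&\text{(low)}.
\end{align}
If $(m,j)$ comes from a band density and $(\tilde m,\tilde\jmath)$ comes from a density of either kind, then Lemma~\ref{lem:divcurl} yields, uniformly in $y$,
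\begin{equation}
\label{eq:interaction}
\Big|\iint\varphi^2\,(m\,\tilde\jmath^{\,y}-j\,\tilde m^y)\,dx\,dt\Big|\les\eps^2(\sA+\sW+\nu^2).
\end{equation}

\subsection{The defocusing sign}

For a band, we write $\rho_n,j_n$ for the symbols of the corrected mass and its flux, and $p_n,q_n$ for those of the corrected momentum and its flux. Let
\begin{equation*}
\gamma(r)=\frac23\Big(\frac{r}{\omega'(r)}-\frac{r^2}{\omega(2r)-2\omega(r)}\Big), \qquad r>0.
\end{equation*}
For $\lambda=0$, this is $\frac23r^{1-\alpha}$ times the left-hand side of~\eqref{eq:sign}. It is positive, because $2^{\alpha+1}>\alpha+3$ for $\alpha>1$.

\begin{lemma}[Diagonal flux]
\label{lem:sign}
Let $r\in\supp\psi$. At the point $(r,-r,r,-r)$,
\begin{equation*}
(q_4-\omega'(r)p_4)-r\,(j_4-\omega'(r)\rho_4)=\gamma(r)\,\rho_2(r,-r).
\end{equation*}
\end{lemma}

\begin{proof}
Let $m_2$ be either band density, with corrections as in~\eqref{eq:homological}, and let $f(r)=m_2(r,-r)$. At the point $(r+\tau,-r+\tau,r+\tau,-r+\tau)$, we have $\kappa=4\tau$, $\Omega=4\tau\omega'(r)+O(\tau^3)$, and $s_4=O(\tau^2)$. Since $m_3$ is even, we also have
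\begin{equation*}
Em_3=\tfrac12\big(Y(\tau)-Y(-\tau)\big)+4\tau\,m_3(2\tau,r+\tau,-r+\tau),
\end{equation*}
where $Y(\tau)=(2r+2\tau)\,m_3(2r+2\tau,-r+\tau,-r+\tau)$. Divide the second equation in~\eqref{eq:homological} by $4\tau$ and let $\tau\to0$. On the diagonal, this gives
\begin{equation}
\label{eq:diagflux}
j_4-\omega'(r)m_4=\tfrac14Y'(0)+m_3(0,r,-r).
\end{equation}

At the point $(\tau,r,-r-\tau)$, we have $\kappa=0$, $\Omega=-\tau\omega'(r)+o(\tau)$, and $Em_2=\frac23[(r+\tau)f(r+\tau)-rf(r)]$. Hence,
\begin{equation*}
m_3(0,r,-r)=\frac23\,\frac{f(r)+rf'(r)}{\omega'(r)}.
\end{equation*}
To compute $Y$, we use~\eqref{eq:nearL2} with $-r$ in place of $r$. Since $2r\notin\supp\psi$,
\begin{equation*}
Em_2(2r+2\tau,-r+\tau,-r+\tau)=\tfrac43(r+3\tau)\,m_2(r+3\tau,-r+\tau).
\end{equation*}
The function $m_2(r_1,-r_2)$ is symmetric in $(r_1,r_2)$, so the last factor is $f(r+\tau)+O(\tau^2)$. Thus, $Y(\tau)=Y_0(\tau)f(r+\tau)+O(\tau^2)$, where $Y_0$ is smooth and independent of $m_2$, and
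\begin{equation*}
Y_0(0)=-\frac83\,\frac{r^2}{\omega(2r)-2\omega(r)}.
\end{equation*}
The right-hand side of~\eqref{eq:diagflux} is therefore $\gamma f'+\gamma_0f$, with $\gamma_0$ independent of $m_2$. Passing from the mass to the momentum replaces $f$ by $rf$, and the lemma follows.
\end{proof}

\section{Interaction Morawetz estimates}
\label{sec:morawetz}

The goal of this section is the following estimate, which drives the induction.

\begin{proposition}[Quadratic gain]
\label{pro:key}
Let $\psi\in C^\infty_0(0,\infty)$ and $N\geq1$. There are $\lambda_*>0$ and finitely many $\psi_i\in C^\infty_0(0,\infty)$ such that, if $|\lambda|\leq\lambda_*$ and~\eqref{eq:standing} holds, then
\begin{equation*}
\norm{\psi(D)u}_{L^\infty(I\times\R)}^2\les\sum_i\norm{\psi_i(D)u(0)}_{U^2}^2+\eps^{-1}\nu^2+\eps^N\Lambda.
\end{equation*}
\end{proposition}

Let $z=\psi(D)u$ and $\tilde z=\tilde\psi(D)u$, where $\psi$ and $\tilde\psi$ are supported within a small distance $h$ of $r_1>0$ and $r_2>0$, respectively. Let $(\rho,j)$, $(p,q)$ and $(\tilde\rho,\tilde\jmath)$, $(\tilde p,\tilde q)$ be the corrected mass and momentum laws of the two bands, and set
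\begin{equation*}
F=\rho\,\tilde q^{\,y}-j\,\tilde p^{\,y}+q\,\tilde\rho^{\,y}-p\,\tilde\jmath^{\,y}=F_4+\dots+F_8,
\end{equation*}
where $F_n$ has degree $n$ in $u$. By~\eqref{eq:interaction},
\begin{equation}
\label{eq:Fbound}
\Big|\iint\varphi^2F\,dx\,dt\Big|\les\eps^2(\sA+\sW+\nu^2).
\end{equation}

We first examine $F_4$. As a form in $(z,\bar z,\tilde z^y,\overline{\tilde z^y})$, it has the symbol
\begin{equation*}
\tfrac12(b-b')\big(c(\xi_1,\xi_2)-c(\xi_3,\xi_4)\big), \qquad b=\xi_1+\xi_4,\quad b'=\xi_2+\xi_3.
\end{equation*}
Write $c(\xi_3,\xi_4)=c(-\xi_4,-\xi_3)$ and use~\eqref{eq:cdef}. The two arguments of $\omega'$ are positive and differ by $sb-(1-s)b'$. Since $\omega''>0$, we obtain $c(\xi_1,\xi_2)-c(\xi_3,\xi_4)=bc_1-b'c_2$ with smooth positive functions $c_1,c_2$. The symbol thus equals
\begin{equation*}
-bb'(c_1+c_2)+\tfrac12\kappa(bc_1+b'c_2).
\end{equation*}
The second term is covered by~\eqref{eq:totalderiv}. In the first, we apply Lemma~\ref{lem:freeze} to $c_1+c_2$ at $(r_1,-r_1,r_2,-r_2)$, where its value is some $c_*>0$. With $\mathcal D(y)=\norm{\p_x(z\,\overline{\tilde z^y})}_2^2$, this gives
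\begin{multline}
\label{eq:F4}
\Big|\iint\varphi^2\big(F_4-c_*|\p_x(z\,\overline{\tilde z^y})|^2\big)\,dx\,dt\Big| \\
\leq C_0\int \mathcal D(y+w_4-w_1)^{\frac12}\,\mathcal D(y+w_3-w_2)^{\frac12}\,d|\mu_h|(w)+C\eps^2\sA.
\end{multline}
Here $C_0$ depends only on $\varphi_0$, and $\int\la hw\ra^\sigma d|\mu_h|\les h^\sigma$ with a constant independent of $h$, $\psi$, and $\tilde\psi$. The function $\mathcal D$ is bounded, since $u$ is a bounded smooth solution.

\begin{lemma}[$L^6$ estimate]
\label{lem:L6}
We have $\sS\les\eps^\sigma(\sA+\sW)+\nu^2$.
\end{lemma}

\begin{proof}
Take $\tilde\psi=\psi=\vartheta^3$, where $\vartheta\geq0$ is smooth, and let $z_*=(\gamma^{1/6}\vartheta^2)(D)u$. Every wave is a finite sum of convolutions of such functions $z_*$ with Schwartz functions, so it suffices to estimate $\norm{z_*}_6^6$. All symbols in $F$ are admissible. By Lemma~\ref{lem:multi}(iv), $\norm{F_7}_1+\norm{F_8}_1\les\eps\sW$. For $n=3,4$, let
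\begin{equation*}
T_n=\rho_2\otimes q_n-j_2\otimes p_n+q_2\otimes\rho_n-p_2\otimes j_n.
\end{equation*}
This symbol appears twice in $F_{n+2}$: once with its first two arguments translated by $y$, and once with the others translated by $y$.

\emph{1. Quintic terms}. We localize $T_3$ near a point of its support. If $\kappa\neq0$ there, we use~\eqref{eq:totalderiv}. If the point is transversal, the contribution is $O(\eps\sB)$. In the remaining case, four coordinates have a common modulus $r$. By Lemma~\ref{lem:cubic}(c), the fifth has a different modulus and is among the last three. Thus, the first two coordinates are $\pm(r,-r)$ with $r\in\supp\psi$. The last three sum to zero, so they are a permutation of $(0,r,-r)$ or $\pm(-2r,r,r)$.

We may assume that the exceptional coordinate is $\xi_3$. By Lemma~\ref{lem:cubic}(b), near this point,
\begin{equation*}
T_3=\big(V-c(\xi_1,\xi_2)\big)(\rho_2\otimes p_3-p_2\otimes\rho_3)+T'.
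\end{equation*}
In the first case, $V=c(\xi_4,\xi_5)$ and $T'=\frac23(\rho_2\otimes p_2-p_2\otimes\rho_2)(\xi_1,\xi_2,\xi_4,\xi_5)$. In the second, $V=\frac12(\omega'(\xi_4)+\omega'(\xi_5))$ and $T'=0$. Both $V-c(\xi_1,\xi_2)$ and $T'$ are smooth functions of $(\xi_1,\xi_2,\xi_4,\xi_5)$, and they vanish when these four coordinates have equal moduli. Hence, they are combinations, with smooth coefficients, of null factors in these coordinates. In each resulting term, we use~\eqref{eq:pair2} for the null factor, \eqref{eq:pair1} for $\xi_3$ and one of the two remaining coordinates, and the $L^\infty$ bound for the last factor. Altogether,
\begin{equation*}
\Big|\iint\varphi^2F_5\,dx\,dt\Big|\les\eps(\sA+\sB).
\end{equation*}

\emph{2. Sextic terms}. By Lemma~\ref{lem:cubic}(c), the products of two cubic symbols are supported in transversal points, and they contribute $O(\eps^2\sB)$. The part of $T_4$ away from the monochromatic points with $\kappa=0$ contributes $O(\eps(\sA+\sW))$, by~\eqref{eq:totalderiv} and Lemma~\ref{lem:multi}(iii). The rest of $T_4$ splits into $2\cdot6=12$ pieces according to the signs of the coordinates. By symmetry, each piece may be placed in the orthant of Lemma~\ref{lem:diag}. By Lemma~\ref{lem:sign}, its value at $(r,-r,r,-r,r,-r)$ is
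\begin{equation*}
\rho_2(r,-r)\big[(q_4-\omega'(r)p_4)-r(j_4-\omega'(r)\rho_4)\big]=\tfrac14\gamma(r)\vartheta(r)^{12}.
\end{equation*}
This is also the diagonal value of the symbol of $\frac14|z_*|^6$. The translation by $y$ multiplies the piece by an exponential which equals $1$ on the diagonal and has norm $O(\la y\ra^\sigma)$ in $\cF$. Lemma~\ref{lem:diag} therefore gives
\begin{equation*}
\Big|\iint\varphi^2(F_6-6|z_*|^6)\,dx\,dt\Big|\les\la y\ra^\sigma\eps^\sigma(\sA+\sW).
\end{equation*}

\emph{3. Absorption}. Let $\mathcal D_*=\sup_y\la hy\ra^{-\sigma}\mathcal D(y)$. Combining the above with~\eqref{eq:Fbound} and~\eqref{eq:F4}, we obtain
\begin{multline*}
\iint\varphi^2\big(c_*|\p_x(z\,\overline{z^y})|^2+6|z_*|^6\big)\,dx\,dt\\
\leq C_1h^\sigma\la hy\ra^\sigma \mathcal D_*+C\la y\ra^\sigma\big(\eps^\sigma(\sA+\sW)+\nu^2\big),
\end{multline*}
where $C_1$ is independent of $h$ and $\vartheta$. Fix $h$ with $C_1h^\sigma\leq c_*/2$. Divide by $\la hy\ra^\sigma$ and take the supremum over $x_0$ and $y$. This gives $\mathcal D_*\les\eps^\sigma(\sA+\sW)+\nu^2$. The case $y=0$ then gives the same bound for $\norm{z_*}_6^6$.
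\end{proof}

\begin{lemma}[Bilinear estimates]
\label{lem:bilinear}
We have $\sB\les\eps(\sA+\sW)+\nu^2+\sS+\sW^{1/2}\sS^{1/2}$.
\end{lemma}

\begin{proof}
We treat the two types in~\eqref{eq:Btypes} in turn.

\emph{1. Two waves}. By a partition of unity, we may assume that $z$ and $\tilde z$ are as above. We may take $h$ as small as we wish, and the constants $c_*$ and $C_0$, as well as the constant in the bound for $\mu_h$, are locally uniform in $(r_1,r_2)$. The symbols of $F_5$ have no monochromatic points in their supports, by Lemma~\ref{lem:cubic}(c). Hence, Lemma~\ref{lem:multi}(iii)--(iv) gives
\begin{equation}
\label{eq:higherterms}
\norm{F_5}_1+\dots+\norm{F_8}_1\les\eps\sW+\sS+\sW^{1/2}\sS^{1/2},
\end{equation}
uniformly in $y$. The integral on the right-hand side of~\eqref{eq:F4} is $O(h^\sigma\sup\mathcal D)$. We take the supremum over $x_0$ and $y$ and absorb this term. Together with~\eqref{eq:Fbound}, this bounds $\sup\mathcal D$ as claimed.

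\emph{2. A wave and a low frequency}. Again, we may assume that $\psi$ is supported within distance $h$ of some $r_1 \gg h$. Let $\tilde\psi\in C^\infty_0(-h,h)$ be even and equal to $1$ near the origin, and let $\tilde\ell=\tilde\psi(D)u$. Then
\begin{equation*}
\ell=\psi_0(D)\tilde\ell+(\psi_0(1-\tilde\psi))(D)u.
\end{equation*}
The frequencies of the last term are non-zero and smaller in modulus than those of $z$, so it is covered by~\eqref{eq:pair1} and Step~1. It remains to estimate $\sup_y\norm{z\tilde\ell^y}_2^2$.

Let $(\tilde\rho,\tilde\jmath)$ be the corrected law of the low density $\tilde\ell^2$, and now set $F=j\tilde\rho^{\,y}-\rho\tilde\jmath^{\,y}$. Then~\eqref{eq:Fbound} holds by~\eqref{eq:interaction}. The estimate~\eqref{eq:higherterms} holds by Lemma~\ref{lem:cubic}(c), since $h<\min\supp\psi$. As a form in $(z,\bar z,\tilde\ell^y,\tilde\ell^y)$, the quartic part has the symbol $c(\xi_1,\xi_2)-c(\xi_3,\xi_4)$, whose value at $(r_1,-r_1,0,0)$ is $\omega'(r_1)>0$. By Lemma~\ref{lem:freeze},
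\begin{equation*}
\Big|\iint\varphi^2\big(F_4-\omega'(r_1)|z\tilde\ell^y|^2\big)\,dx\,dt\Big|\leq C_1h^\sigma\sup_{y'}\norm{z\tilde\ell^{y'}}_2^2,
\end{equation*}
with $C_1$ independent of $h$. We conclude as in Step~1.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:key}]
Since $\sW^{1/2}\sS^{1/2}\leq\eps^{\sigma/2}\sW+\eps^{-\sigma/2}\sS$, Lemmas~\ref{lem:L6} and~\ref{lem:bilinear} give
\begin{equation}
\label{eq:Wrec}
\sW\les\eps^{\sigma/2}(\sA+\sW)+\eps^{-1}\nu^2.
\end{equation}
Next, integrate the corrected mass law of a band against $\varphi$. The quadratic flux is a bilinear form in $z$ and $\bar z$, so its $U^1$ norm is $O(\norm{z}_{U^2}^2)$. The cubic and quartic parts of the density and flux are $O(\eps\sA)$ in $\norm{\cdot}_{\infty,1}$. With~\eqref{eq:bandlaw}, we find
\begin{equation*}
\norm{z(t)}_{U^2}^2\les\norm{z(0)}_{U^2}^2+\frac1\Lambda\int_0^t\norm{z(t')}_{U^2}^2\,dt'+\eps\sA+\sW+\nu\sA^{1/2}.
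\end{equation*}
Every wave is a finite sum of bands. By Gr\"onwall's inequality, the bound $\nu\sA^{1/2}\leq\eps\sA+\eps^{-1}\nu^2$, and~\eqref{eq:Wrec}, we obtain
\begin{equation*}
\sA+\sW\les\sA_0+\eps^{-1}\nu^2+\eps^{\sigma/2}(\sA+\sW).
\end{equation*}
The sums on the right involve new cut-offs, but the same estimate applies to them. We iterate $\lceil2N/\sigma\rceil$ times and then use the trivial bound $\sA+\sW\les\Lambda$, which follows from~\eqref{eq:standing}. Only finitely many symbols have been used, and they determine $\lambda_*$. Since $\norm{\psi(D)u}_{L^\infty}^2\les\sA$, the proof is complete.
\end{proof}

\section{Bounded solutions}

We return to the original equation, in which $\lambda$ is fixed and arbitrary. Constants may now depend on $\theta$.

\subsection{Induction on scales}

Let $T\geq1$, and let $u$ be a bounded smooth solution on $[0,T']\times\R$, $T'\leq T$, with initial datum $u_0$. Fix an integer $B\geq4\alpha+1$. For dyadic $M\geq1$, consider the statement
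\begin{equation}
\label{eq:HM}
\tag{$H_M$}
\norm{P_{>M'}u}_{L^\infty([0,T']\times\R)}\leq(M')^{-B}\quad\text{for all dyadic }M'\geq M.
\end{equation}

\begin{lemma}[Local mass]
\label{lem:mass}
There is $c_0\in(0,1]$, depending on $\norm{u_0}_{L^\infty}$, with the following property. If~\eqref{eq:HM} holds and $TM^{1-\alpha}\leq c_0$, then, with $R=TM^\alpha$,
\begin{equation*}
\mathcal M(t):=\sup_{x_0\in\R}\frac1R\int_{x_0}^{x_0+R}u(t,x)^2\,dx\les1+\norm{u_0}_{L^\infty}^2, \qquad t\in[0,T'].
\end{equation*}
\end{lemma}

\begin{proof}
Let $U=P_{\leq M}u$, $g=P_{>M}u$, and $c_M=c(\xi_1,\xi_2)\chi_0(\xi_1/2M)\chi_0(\xi_2/2M)$. Then
\begin{equation}
\label{eq:masslaw}
\p_t(u^2)+\p_x\big(c_M[U]+\tfrac43u^3\big)=-2\ii\big(U\omega(D)g+g\,\omega(D)U+g\,\omega(D)g\big).
\end{equation}
By scaling, the kernels of $c_M$ and $\omega(D)P_{\leq M}$ have $L^1$ norms $O(M^\alpha)$ and $O(M^{\alpha+1})$, respectively. Summing over dyadic frequencies in~\eqref{eq:HM}, we have
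\begin{equation*}
\norm{\omega(D)g}_{L^\infty}+M^{\alpha+1}\norm{g}_{L^\infty}\les M^{\alpha+1-B}\leq M^{1-\alpha}\leq T^{-1}.
\end{equation*}
Hence, the average of the modulus of the right-hand side of~\eqref{eq:masslaw} over an interval of length $R$ is $O((1+\mathcal M)/T)$. Bernstein's inequality gives $\norm{u(t)}_{L^\infty}\les1+(MR\mathcal M(t))^{1/2}$. We integrate~\eqref{eq:masslaw} against $\varphi_0((x-x_0)/R)$ and obtain
\begin{equation*}
\mathcal M(t)\les\mathcal M(0)+\frac1T\int_0^t\Big(1+\mathcal M+(TM^{1-\alpha})^{\frac12}\mathcal M^{\frac32}\Big)\,dt'.
\end{equation*}
As long as $c_0\mathcal M\leq1$, Gr\"onwall's inequality gives the stated bound. Since $\mathcal M$ is continuous, this condition persists on $[0,T']$ when $c_0$ is small.
\end{proof}

\begin{lemma}[Induction step]
\label{lem:step}
Let $0<\beta<\alpha-1$. There is $C_*$, depending on $\beta$, $B$, and an upper bound for $\norm{u_0}_{W^{2B,\infty}}$, such that $(H_M)$ implies $(H_{M/2})$ whenever
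\begin{equation}
\label{eq:threshold}
M^{\alpha-1-\beta}\geq C_*T.
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ be obtained from $u$ by the scaling~\eqref{eq:scaling}, and set
\begin{equation*}
\Lambda=TM^{\alpha+1}\leq M^{2\alpha}, \qquad \eps=M^{-\beta/2}.
\end{equation*}
Then $v$ is defined on a time interval of length at most $\Lambda$, and a spatial interval of length $\Lambda$ corresponds to one of length $R=TM^\alpha$ in the original variables. If $C_*$ is large, then Lemma~\ref{lem:mass} and~\eqref{eq:HM} give
\begin{equation*}
\norm{v}_{\infty,2}^2\leq CTM^{1-\alpha}\leq\eps^2, \qquad \nu=\Lambda^2\norm{P_{>1}v}_{L^\infty}^2\leq M^{2\alpha-2B}\leq\eps^2.
\end{equation*}
Thus, $v$ satisfies~\eqref{eq:standing}.

Write $\chi_0(\xi)-\chi_0(2\xi)=\psi(\xi)+\psi(-\xi)$ with $\psi\in C^\infty_0(0,\infty)$, and fix $N$ with $N\beta/2\geq2\alpha+4B$. For large $C_*$, the rescaled coefficients $M^{\alpha_l-\alpha}\lambda_l$ are small enough for Proposition~\ref{pro:key} to apply. The cut-offs $\psi_i$ vanish near the origin, so
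\begin{equation*}
\norm{\psi_i(D)v(0)}_{U^2}^2\les\Lambda M^{-2\alpha-4B}\norm{u_0}_{W^{2B,\infty}}^2\les M^{-4B}.
\end{equation*}
Also, $\eps^N\Lambda\leq M^{-4B}$ and $\eps^{-1}\nu^2\leq M^{5\alpha-4B}$. Undoing the scaling, we find
\begin{equation*}
\norm{(P_{\leq M}-P_{\leq M/2})u}_{L^\infty}\leq CM^{\alpha+\frac52\alpha-2B}\leq CM^{-B-1}.
\end{equation*}
This is at most $M^{-B}$ when $C_*$ is large. Hence, $\norm{P_{>M/2}u}_{L^\infty}\leq2M^{-B}\leq(M/2)^{-B}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The equation is invariant under $(t,x)\to(-t,-x)$, so we only consider $t\geq0$.

\emph{1. A priori estimates}. Let $u$ be as in the previous subsection, and let $B=\max(k+1,\lceil4\alpha\rceil+1)$. Since all derivatives of $u$ are bounded, \eqref{eq:HM} holds for some $M$, which may depend on $u$. By Lemma~\ref{lem:step}, it then holds for the smallest dyadic $M$ satisfying~\eqref{eq:threshold}. For this $M$, Lemma~\ref{lem:mass} and Bernstein's inequality give
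\begin{equation*}
\norm{\p_x^ku}_{L^\infty([0,T']\times\R)}\les M^k(TM^{\alpha+1})^{\frac12}+\sum_{M'\geq M}(M')^{k-B}\les M^{k+\alpha}\les T^{\frac{k+\alpha}{\alpha-1-\beta}}.
\end{equation*}
Choosing $\beta$ small proves~\eqref{eq:growth} for every bounded smooth solution, on its interval of existence.

\emph{2. Existence}. We use the classical local theory~\cite{Kato,ABFS}, which is based on the energy method and applies because $\p_x\theta(D)$ is a skew-adjoint Fourier multiplier. For a datum in $H^\infty=\bigcap_sH^s(\R)$, it provides a solution in $C^\infty([0,T^*);H^\infty)$, and if the maximal time $T^*$ is finite, then $\norm{\p_xu(t)}_{L^\infty}$ is unbounded as $t\to T^*$. Such a solution is a bounded smooth solution, so $T^*=\infty$ by Step~1.

We apply this to the data $\chi_0(x/m)u_0(x)$, $m\geq1$, which are bounded in $C^\infty_b(\R)$. By Step~1 and the equation, all spacetime derivatives of the solutions are bounded on compact time intervals, uniformly in $m$. A subsequence therefore converges in $C^\infty_{\rm loc}$. For a large integer $d$, we may write
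\begin{equation}
\label{eq:kernel}
\omega(D)f=K*(1-\p_x^2)^df, \qquad \la x\ra K\in L^1(\R),
\end{equation}
since $\omega(\xi)(1+\xi^2)^{-d}$ and its derivative are Fourier transforms of integrable functions. By dominated convergence, we may pass to the limit in the dispersive term. The limit is a global bounded smooth solution with initial datum $u_0$.

\emph{3. Uniqueness}. We use a cut-off energy estimate, as in~\cite{WangBO}. Let $u$ and $\tilde u$ be bounded smooth solutions on $[0,T]$ with the same initial datum. Let $\chi_R=\chi_0(\cdot/R)$ with $R \geq 1$, and let $w_R=\chi_R(u-\tilde u)$. Each derivative of $\chi_R$ of positive order is $O(R^{-1/2})$ in $L^2$, and $\norm{\chi_R^y-\chi_R}_{L^2}\les|y|R^{-1/2}$. By~\eqref{eq:kernel}, the commutator $[\omega(D),\chi_R](u-\tilde u)$ is thus $O(R^{-1/2})$ in $L^2$. Hence,
\begin{equation*}
\norm{\p_tw_R+\ii\omega(D)w_R+\p_x((u+\tilde u)w_R)}_{L^2(\R)}\les R^{-\frac12},
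\end{equation*}
with a constant depending on the two solutions. Since $w_R(0)=0$, the $L^2$ energy estimate gives $\norm{w_R(t)}_{L^2}\les R^{-1/2}$ on $[0,T]$. Sending $R\to\infty$, we conclude that $u=\tilde u$.

\emph{4. Local stability}. By the compactness argument of Step~2, every subsequence of the solutions has a further subsequence converging in $C^\infty_{\rm loc}$ to a bounded smooth solution with initial datum $u_0$. By Step~3, the limit is $u$. \qed

\begin{thebibliography}{99}

\bibitem{ABFS}
L.~Abdelouhab, J.~L. Bona, M.~Felland, and J.-C. Saut, \emph{Nonlocal models for nonlinear, dispersive waves}, Phys. D \textbf{40} (1989), 360--392.

\bibitem{Benjamin}
T.~B. Benjamin, \emph{A new kind of solitary wave}, J. Fluid Mech. \textbf{245} (1992), 401--411.

\bibitem{BDGL}
I.~Binder, D.~Damanik, M.~Goldstein, and M.~Lukic, \emph{Almost periodicity in time of solutions of the KdV equation}, Duke Math. J. \textbf{167} (2018), 2633--2678.

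\bibitem{CKV}
A.~Chapouto, R.~Killip, and M.~Vi\c{s}an, \emph{Bounded solutions of KdV: uniqueness and the loss of almost periodicity}, Duke Math. J. \textbf{173} (2024).

\bibitem{CKSTT1}
J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao, \emph{Sharp global well-posedness for KdV and modified KdV on $\mathbb R$ and $\mathbb T$}, J. Amer. Math. Soc. \textbf{16} (2003), 705--749.

\bibitem{CKSTT2}
J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\mathbb R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004), 987--1014.

\bibitem{DG}
D.~Damanik and M.~Goldstein, \emph{On the existence and uniqueness of global solutions for the KdV equation with quasi-periodic initial data}, J. Amer. Math. Soc. \textbf{29} (2016), 825--856.

\bibitem{Deift}
P.~Deift, \emph{Some open problems in random matrix theory and the theory of integrable systems}, Integrable systems and random matrices, Contemp. Math., vol. 458, Amer. Math. Soc., 2008, pp.~419--430.

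\bibitem{Dodson}
B.~Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\geq3$}, J. Amer. Math. Soc. \textbf{25} (2012), 429--463.

\bibitem{DSS}
B.~Dodson, A.~Soffer, and T.~Spencer, \emph{The nonlinear Schr\"odinger equation on $\mathbb Z$ and $\mathbb R$ with bounded initial data: examples and conjectures}, J. Stat. Phys. \textbf{180} (2020), 910--934.

\bibitem{Fink}
A.~M. Fink, \emph{Almost periodic differential equations}, Lecture Notes in Math., vol. 377, Springer, 1974.

\bibitem{FritzDobrushin}
J.~Fritz and R.~L. Dobrushin, \emph{Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction}, Comm. Math. Phys. \textbf{57} (1977), 67--81.

\bibitem{HIKK}
S.~Herr, A.~D. Ionescu, C.~E. Kenig, and H.~Koch, \emph{A para-differential renormalization technique for nonlinear dispersive equations}, Comm. Partial Differential Equations \textbf{35} (2010), 1827--1875.

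\bibitem{IT1}
M.~Ifrim and D.~Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi \textbf{11} (2023), arXiv:2205.12212.

\bibitem{IT4}
M.~Ifrim and D.~Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations}, arXiv:2410.10052 (2024).

\bibitem{Johnson}
M.~A. Johnson, \emph{Stability of small periodic waves in fractional KdV-type equations}, SIAM J. Math. Anal. \textbf{45} (2013), 3168--3193.

\bibitem{Kato}
T.~Kato, \emph{Quasi-linear equations of evolution, with applications to partial differential equations}, Spectral theory and differential equations, Lecture Notes in Math., vol. 448, Springer, 1975, pp.~25--70.

\bibitem{Kawahara}
T.~Kawahara, \emph{Oscillatory solitary waves in dispersive media}, J. Phys. Soc. Japan \textbf{33} (1972), 260--264.

\bibitem{Kotani}
S.~Kotani, \emph{Korteweg--de Vries flows with general initial conditions}, Mathematical Physics Studies, Springer, Singapore, 2024.

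\bibitem{KWXZ}
S.~Kotani, Yiqian Wang, J.~Xu, and S.~Zhang, \emph{Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions}, arXiv:2609.23324 (2026).

\bibitem{Papenburg}
H.~Papenburg, \emph{Local wellposedness of dispersive equations with quasi-periodic initial data}, arXiv:2402.14329 (2024).

\bibitem{PV}
F.~Planchon and L.~Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 261--290.

\bibitem{Schippa}
R.~Schippa, \emph{Low-regularity well-posedness for dispersive equations with derivative nonlinearity and quasi-periodic initial data}, arXiv:2608.09470 (2026).

\bibitem{SuZhao}
Q.~Su and Z.~Zhao, \emph{Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$}, arXiv:2609.24830 (2026).

\bibitem{WangBO}
Yubo Wang, \emph{Global well-posedness of the Benjamin--Ono equation with non-decaying initial data}, arXiv:2612.39474.

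\bibitem{WangKdV}
Yubo Wang, \emph{Global well-posedness of the Korteweg--de Vries equation with smooth non-decaying initial data}, arXiv:2612.41665.

\bibitem{Zhao}
J.~Zhao, \emph{Local well-posedness for dispersive equations with bounded data}, arXiv:2409.04706 (2024).

\end{thebibliography}

\end{document}
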